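\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathcal E}\newcommand{\OO}{\mathcal O}\newcommand{\M}{\mathcal M}
\newcommand{\ff}{\mathbf f}\newcommand{\ba}{\mathbf a}\newcommand{\dd}{\mathfrak d}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\SO}{\mathrm{SO}}\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\vol}{vol}
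\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\rank}{rank}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\numberwithin{equation}{section}

\title[Hyperelliptic Jacobians with two-torsion]{Ranks and Selmer groups in the families of hyperelliptic Jacobians with prescribed two-torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Klagsbrun and Lemke Oliver showed that a rational point of order two makes the $2$-Selmer group of an elliptic curve unbounded on average. We determine the effect of arbitrary rational two-torsion on Jacobians of odd degree hyperelliptic curves of every genus. However the two-torsion is prescribed, the average Mordell--Weil rank is bounded. The average size of the $2$-Selmer group is also bounded, with exactly two exceptions in each genus, where it has order $\sqrt{\log X}$. In one of these, the $2$-rank of the Tate--Shafarevich group is distributed as the positive part of a normal variable of growing variance.
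\end{abstract}

\maketitle

\section{Introduction and statement of results}

Bhargava and Shankar \cite{BS} proved that the $2$-Selmer groups of elliptic curves over $\Q$ have bounded average size, and Bhargava and Gross \cite{BG} proved the same for Jacobians of odd degree hyperelliptic curves of any genus. The average rank in these families is therefore bounded. Jacobians with rational two-torsion form a thin subset, about which these theorems say nothing, and Klagsbrun and Lemke Oliver \cite{KLO} found that it can behave quite differently. For elliptic curves with a point of order two, the logarithm of a Tamagawa ratio obeys an Erd\H os--Kac law, and the average size of the $2$-Selmer group is unbounded. This raises two questions. Which kinds of two-torsion make Selmer groups large? And when they are large, is the rank responsible? For elliptic curves with a point of order two, Bhargava and Ho \cite{BH} bounded the average rank by passing to $3$-descent. Here we answer both questions in every higher genus and for every kind of two-torsion.

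Let $J$ be the Jacobian of $y^2=F(x)$, where $F$ is monic and separable of degree $2g+1$. The group $J(\Q)[2]$ is read off from the factorization $F=f_1\cdots f_m$ into monic irreducibles, and has order $2^{m-1}$. We call the partition $(n_1,\dots,n_m)$ of $2g+1$, where $n_i=\deg f_i$, the {\bf type} of the curve. Fix a type, and let $\E(X)$ be the set of tuples $\ff=(f_1,\dots,f_m)$ of distinct monic irreducible polynomials in $\Z[x]$ of these degrees such that the coefficient of $x^{n_i-k}$ in $f_i$ has absolute value at most $X^k$. Write $J_\ff$ for the corresponding Jacobian. Our main theorem is the following.

\begin{theorem}\label{thm:rank}
For every $g\geq2$ and every type, we have
\[
\frac1{\#\E(X)}\sum_{\ff\in\E(X)}2^{\frac12\rank J_\ff(\Q)}\ll1.
\]
In particular the average rank is bounded, and the proportion of Jacobians of rank at least $r$ is $O(2^{-r/2})$.
\end{theorem}

For most types this follows from our second theorem, which identifies all the types for which the phenomenon of \cite{KLO} occurs.

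\begin{theorem}\label{thm:selmer}
Let $g\geq2$. As $X\to\infty$,
\[
\frac1{\#\E(X)}\sum_{\ff\in\E(X)}|\Sel_2(J_\ff)|\asymp
\begin{cases}\sqrt{\log X}&\text{for the types $(2,2g-1)$ and $(2,2,2g-3)$,}\\ 1&\text{for all other types.}\end{cases}
\]
For the type $(2,2,2g-3)$, the average of $|\Sel_2(J_\ff)|^{1/2}$ is bounded.
\end{theorem}

Thus only for the type $(2,2g-1)$ can the Selmer rank tend to infinity on a set of positive density. It does so, and the Tate--Shafarevich group accounts for the growth.

\begin{theorem}\label{thm:sha}
Let $g\geq2$ and take the type $(2,2g-1)$. For every $s>0$,
\[
\lim_{X\to\infty}\frac{\#\{\ff\in\E(X):\dim_{\F_2}\Sha(J_\ff)[2]\leq s\sqrt{2\log\log X}\}}{\#\E(X)}=\frac1{\sqrt{2\pi}}\int_{-\infty}^se^{-u^2/2}\,du.
\]
The same holds with $\Sel_2(J_\ff)$ in place of $\Sha(J_\ff)[2]$.
\end{theorem}

Yu, Yuan, and Zhou \cite[Theorem 1.3]{YYZ} have shown that a curve of genus $g\geq2$ whose Jacobian has rank $r$ has at most $10^{13}g^8(1+\frac5{4\sqrt g})^r$ rational points. The base is always less than $2$, and is less than $\sqrt2$ when $g\geq10$, so we obtain a corollary.

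\begin{corollary}
The average number of rational points on the curves of a given type is bounded, except possibly for the types $(2,2g-1)$ and $(2,2,2g-3)$ with $g\leq9$.
\end{corollary}

\begin{remark}
We have $\#\E(X)\asymp X^\nu$, where $\nu=\sum_i n_i(n_i+1)/2$. The tuples with a reducible or repeated entry, which we have excluded, number $O(X^{\nu-1/3})$ by the large sieve. Our upper bounds also hold for isomorphism classes of curves ordered as in \cite{BG}. Indeed, there are $\asymp X^{\nu-1}$ normalized models of a given type with roots of size at most $X$, and each has $\asymp X$ translates in $\E(O(X))$.
\end{remark}

\begin{remark}
One expects the average rank to be $1/2$ in each family. We do not prove this, and our constants are not explicit.
\end{remark}

Two types were previously understood. The type $(2g+1)$ is the subject of \cite{BG}. The type $(1,\dots,1)$ is covered by recent work of Koymans and Smith \cite{KS}, who conjecture that Tamagawa ratios account for all unbounded Selmer moments and prove this when the Galois module is constant in the family. Theorem \ref{thm:selmer} confirms their prediction for the first moment in all the intermediate cases, where $J[2]$ varies. For the curves $y^2=xf(x)$, Oller \cite{Oller} has estimated the average sizes of several isogeny Selmer groups. One of these averages has order $\log X$, so his estimates do not bound the average rank.

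We do not look for a representation whose orbits parametrize $\Sel_2(J_\ff)$. Instead, we regard a Selmer element as a tuple of square classes, one for each factor $f_i$, glued together at the primes dividing the resultants. Each class is counted separately as an orbit of an orthogonal group. The parametrization is that of \cite{BG,SW}, and non-split forms of it were counted in \cite{BHS,Siad}. Our quadratic spaces have discriminants as large as a small power of $X$, so we need an estimate in the cusp that is uniform in the space. The large primes are discarded by the method of Erd\H os and Shiu \cite{Shiu}, which was brought to Selmer groups by Koymans, Pagano, and Sofos \cite{KPS} and developed in \cite{KS}. For the type $(2,2g-1)$ no $2$-descent on $J$ can bound the rank, and we carry out a second descent, in the spirit of R\'edei and Cassels, which we average by counting lattice points in biquadratic fields.

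\section{Selmer groups}

In Sections 2--5 we allow $g=1$. Implied constants, and the letter $C$, may depend on the type and on parameters that have been fixed. For a ring $K$ we abbreviate $K^\times/K^{\times2}$ to $K^\times/2$.

Put $K_i=\Q[x]/(f_i)$ and $K_\ff=\prod_iK_i$, and let $\theta$ be the image of $x$. We recall the standard description of $2$-descent \cite{Schaefer}. The group $H^1(\Q,J[2])$ consists of the classes $\delta=(\delta_1,\dots,\delta_m)\in K_\ff^\times/2$ of square norm, and similarly over each $\Q_v$. The Kummer map sends a divisor $\sum a_PP$ of degree zero, supported away from the Weierstrass points, to $\prod(x(P)-\theta)^{a_P}$. If $\mathcal L_v$ is the image of $J(\Q_v)$, then $\Sel_2(J)$ consists of the classes lying in $\mathcal L_v$ for all $v$. For odd $p$ we have $|\mathcal L_p|=2^{k-1}$, where $k$ is the number of irreducible factors of $F$ over $\Q_p$.

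We will count square classes through the following well-known correspondence (see \cite{BG,SW}).

\begin{lemma}\label{lem:param}
Let $k$ be a field of characteristic zero, let $f\in k[x]$ be monic and separable of degree $n$, and let $K=k[x]/(f)=k[\theta]$. For $\delta\in K^\times$, let $V_\delta$ be $K$ with the bilinear form $\Tr(\delta xy/f'(\theta))$. Then $\delta\mapsto(V_\delta,\theta)$ is a bijection from $K^\times/2$ to the isomorphism classes of nondegenerate quadratic spaces equipped with a self-adjoint operator of characteristic polynomial $f$. The automorphism group of $(V_\delta,\theta)$ is $\mu_2(K)$, and $\det V_\delta=(-1)^{n(n-1)/2}\Nm\delta$. If $k=\Q_p$ and $f\in\Z_p[x]$, then $\Z_p[\theta]$ is a unimodular lattice in $V_1$.
\end{lemma}

\begin{proof}
Such a space is free of rank one over $K$, and its form is a linear functional of $xy$. Changing the generator multiplies $\delta$ by a square. The remaining claims follow from Euler's formula, by which $\Tr(\theta^r/f'(\theta))$ is $0$ for $0\leq r\leq n-2$ and is $1$ for $r=n-1$.
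\end{proof}

We call a class in $K^\times/2$ {\bf scalar} if it is in the image of $k^\times$. When $n=2$, Hilbert's Theorem 90 shows that these are exactly the classes of square norm.

\section{Local conditions and the Tamagawa ratio}

Put $\Delta_{ij}=\mathrm{Res}(f_i,f_j)$ for $i<j$, and $\Delta_{ii}=\mathrm{disc}(f_i)$ when $n_i\geq2$. Let $\mathcal T$ be the set of these indices, regarded as edges and loops on $\{1,\dots,m\}$, and let $\Delta=\prod_{\tau\in\mathcal T}\Delta_\tau$. Fix a large constant $p_0$. We say that a prime $p>p_0$ is {\bf good} if $p\nmid\Delta$, a {\bf $\tau$-prime} if $p\mid\Delta_\tau$ and $p^2\nmid\Delta$, and {\bf exceptional} if $p^2\mid\Delta$. These conditions depend only on $\ff\bmod p^2$. The $\Delta_\tau$ are pairwise coprime, absolutely irreducible polynomials in the coefficients. By the Lang--Weil estimate, the three conditions therefore have densities
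\begin{equation}\label{eq:dens}
\pi_p=1-\frac{|\mathcal T|}p+O(p^{-3/2}),\qquad\frac1p+O(p^{-3/2}),\qquad O(p^{-2}).
\end{equation}
At a good prime or a $\tau$-prime, each ring $\Z_p[x]/(f_i)$ is maximal. All primes of $K_\ff$ above $p$ are then unramified, except that above an $ii$-prime there is one ramified prime of $K_i$, of local degree two.

\begin{lemma}\label{lem:local}
Let $\delta\in(K_\ff\otimes\Q_p)^\times/2$ have square norm.
\begin{enumerate}
\item If $p$ is good or an $ii$-prime, then $\delta\in\mathcal L_p$ if and only if all valuations of $\delta$ are even.
\item Let $p$ be an $ij$-prime with $i\neq j$. Let $r_i,r_j\in\Z_p$ be the roots of $f_i,f_j$ that are congruent modulo $p$, and write $F=(x-r_i)(x-r_j)F_0$. Then $\delta\in\mathcal L_p$ if and only if $\delta$ has even valuation at the factors of $F_0$ and
\begin{equation}\label{eq:glue}
\delta(r_i)\,\delta(r_j)\,F_0(r_i)^{\ord_p\delta(r_i)}\in\Q_p^{\times2}.
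\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
In each case the conditions define a group of order $|\mathcal L_p|$. It is therefore enough to verify them for $\delta=\Nm_{k/\Q_p}(x-\theta)$, where $(x,y)$ is a point over a finite extension $k$ and $y\neq0$. If $x$ is not integral, its valuation is even because $\deg F$ is odd. If $x$ reduces to a simple root $\theta$ of $F\bmod p$, then $x-\theta$ has the valuation of $y^2$. Hence $\delta$ has even valuation at all simple factors of $F\bmod p$. With the norm condition, this proves (1).

For (2), if $x$ does not reduce to $r_i$, then $(x-r_i)/(x-r_j)$ is a square and $x-r_i$ has even valuation, so \eqref{eq:glue} holds. Otherwise $(x-r_i)(x-r_j)\in F_0(r_i)k^{\times2}$, and so $\delta(r_i)\delta(r_j)=F_0(r_i)^{[k:\Q_p]}$ modulo squares. This gives \eqref{eq:glue} if $F_0(r_i)$ is a square in $\Q_p$ or if $k$ has even residue degree. In the remaining case $(x-r_i)/(x-r_j)$ is not a square in $k$. Then $x-r_i$ and $x-r_j$ both have valuation at least $e=\ord_k(r_i-r_j)$, the ramification index. One of these valuations equals $e$, and they have the same parity. Thus $\ord_p\delta(r_i)\equiv[k:\Q_p]\pmod2$, as required.
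\end{proof}

Let $S(\ff)\supseteq\Sel_2(J_\ff)$ be the group of classes of square norm that lie in $\mathcal L_p$ at all good primes and all $\tau$-primes. Let $\omega_\tau(\ff)$ and $\omega_{\rm exc}(\ff)$ be the numbers of $\tau$-primes and of exceptional primes. For the two types with $m\in\{2,3\}$ and $n_1=\dots=n_{m-1}=2$, put
\[
t(\ff)=\sum_{i<m}\omega_{ii}(\ff)-\sum_{i<j}\omega_{ij}(\ff).
\]
This plays the role of the logarithmic Tamagawa ratio of \cite{KLO}.

\begin{corollary}\label{cor:lower}
For these two types, $\dim\Sel_2(J_\ff)\geq t(\ff)-O(1+\omega_{\rm exc}(\ff))$.
\end{corollary}

\begin{proof}
Consider the classes $(c_1,\dots,c_{m-1},1)$, where $c_i$ is a product of $ii$-primes. They form a space of dimension $\sum_{i<m}\omega_{ii}-O(1)$. By Lemma \ref{lem:local}, membership in the Selmer group imposes at most one linear condition for each $ij$-prime with $i\ne j$, and $O(1)$ conditions for each prime that is exceptional or at most $p_0$.
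\end{proof}

For upper bounds we discard the large primes. Fix $\vartheta=1/(16g+8)$, and then fix $\eta>0$ sufficiently small in terms of $g$. Constants implied in exponents $O(\eta)$ depend only on $g$.

List the primes $p>p_0$ dividing $\Delta(\ff)$ in increasing order, and let $q$ be the product of the longest initial segment with $q\leq X^\eta$. If all remaining primes exceed $X^{\eta/2}$, put $l=1$. Otherwise $q>X^{\eta/2}$, and we choose $l$ so that the largest prime factor of $q$ lies in $(X^{\eta/2^l},X^{\eta/2^{l-1}}]$. In both cases we write
\[
z=X^{\eta/2^l}.
\]
The primes dividing $q$ are at most $z^2$, and the other primes in the list exceed $z$. Let $\Sigma=\Sigma(\ff)$ consist of $\infty$, the primes up to $p_0$, the exceptional primes, and the primes that divide $\Delta$ but not $q$.

There is a subgroup $S^\flat(\ff)\subseteq S(\ff)$, of index at most $C_0^{|\Sigma|}$ for a constant $C_0$, with two properties: its elements are trivial at all places of $\Sigma$, and each scalar component of an element is represented by a rational number that is a square at all places of $\Sigma$. For the second property, note that the scalar classes in $K_i^\times/2$ modulo those so represented form a group of order at most $8^{|\Sigma|}$. We extend the quotient map linearly to $K_i^\times/2$ and pass to the kernel.

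Given $\delta\in S^\flat(\ff)$, let $I$ be the set of $i$ for which $\delta_i$ is not scalar. Choose squarefree integers $c_i$, which are squares at all places of $\Sigma$, with
\[
\Nm\delta_i=c_i\quad(i\in I),\qquad\qquad\delta_i=c_i\quad(i\notin I).
\]
By Lemma \ref{lem:local} we can write $c_i=\prod_{\tau\ni i}e_\tau$, where $e_\tau$ is a product of $\tau$-primes dividing $q$. Let $\Gamma=\{\tau:e_\tau>1\}$. We call $\sigma=(I,\Gamma)$ the {\bf shape} of $\delta$. By Lemma \ref{lem:local} and the end of Section 2, shapes obey the following rules:
\begin{itemize}
\item each end of an edge of $\Gamma$ either lies in $I$ or has $n_i=1$;
\item $\Gamma$ can have a loop at $i$ only if $n_i=2$ and $i\notin I$;
\item if $i\in I$ then $n_i\geq2$, and if moreover $n_i=2$ then $c_i>1$.
\end{itemize}
The $e_\tau$ are pairwise coprime, so whether $c_i=c_j$ depends only on $\Gamma$. Let $N_\sigma(\ff)$ be $C_0^{|\Sigma|}$ times the number of elements of $S^\flat(\ff)$ of shape $\sigma$. Then
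\begin{equation}\label{eq:shapes}
|\Sel_2(J_\ff)|\leq|S(\ff)|\leq\sum_\sigma N_\sigma(\ff).
\end{equation}

We attach to $(\ff,\delta)$ the {\bf datum} $\dd=(l,q,\ba,(e_\tau))$, where $\ba=\ff\bmod q^2$. There are $X^{O(\eta)}$ data. Let $|\dd|$ be $2^l$ plus the number of exceptional primes dividing $q$. Then $|\Sigma|\ll|\dd|$. Also $C^{|\dd|}=X^{o(1)}$, because a squarefree integer exceeding $X^{\eta/2}$ has a prime factor $\gg\log X$.

\section{Counting square classes}

Fix a shape $\sigma$ and a datum $\dd$. For $p\mid q$, define
\[
\mu_p=\begin{cases}
1+\leg{c_i}p&\text{if $p$ is an $ii$-prime, $i\in I$ and $n_i=2$,}\\
1/2&\text{if $p$ is an $ij$-prime, $i\neq j$, and $i$ or $j$ lies in $I$,}\\
0&\text{if $p$ is an $ij$-prime, $i\neq j$, $i,j\notin I$, and $(c_i,c_j)$ fails \eqref{eq:glue},}\\
1&\text{otherwise,}
\end{cases}
\]
and put
\[
\M_\sigma(\dd)=\frac{X^\nu}{q^{2(2g+1)}}\prod_{p\mid q}\mu_p\prod_{p_0<p\leq z,\ p\nmid q}\pi_p.
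\]

\begin{proposition}\label{prop:count}
The number of pairs $(\ff,\delta)$ of shape $\sigma$ and datum $\dd$, with $\ff\in\E(X)$ and $\delta\in S^\flat(\ff)$, is $\ll C^{|\dd|}\M_\sigma(\dd)+X^{\nu-\vartheta/2}$.
\end{proposition}

We use two standard analytic facts. The first is the one-sided bound
\begin{equation}\label{eq:onesided}
\sum_{y<p\leq y'}\frac{\chi(p)}p\leq O(1),
\end{equation}
which holds for real nonprincipal characters $\chi$ of modulus at most $y^{O(1)}$ \cite[Chapter 22]{Kou}. The second is a form of the fundamental lemma of the sieve.

\begin{lemma}\label{lem:sieve}
Let $\Lambda$ be a lattice in $\R^k$, with $k$ bounded, and let $\mathcal B$ be a box whose sides are at least $X^{1/4}$ times as long as the vectors in some basis of $\Lambda$. Let $Q\leq X^{O(\eta)}$ and $z\leq X^\eta$. For $p_0<p\leq z$ with $p\nmid Q$, let $w_p\colon\Lambda/p\Lambda\to[0,1]$ have mean $\bar w_p\geq1-O(1/p)$. Then, for each $a\in\Lambda/Q\Lambda$,
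\[
\sum_{x\in\Lambda\cap\mathcal B,\ x\equiv a}\ \prod_pw_p(x)\asymp\frac{\vol\mathcal B}{Q^k\,\mathrm{covol}\,\Lambda}\prod_p\bar w_p.
\]
\end{lemma}

\begin{proof}
Use the upper and lower beta-sieves of level $z^s$, with $s$ a large constant \cite[Chapter 6]{FI}. The sieve inequalities are multilinear in the $w_p$, so they extend from $\{0,1\}$ to $[0,1]$. Each residue class that arises is counted by volume, with relative error $X^{-1/4+O(\eta)}$.
\end{proof}

We turn to the cusp. Equip $\R^n$ with the antidiagonal form $A_0$, and fix a Haar measure on $H=\SO(A_0)(\R)$. Let $Y_d$ be the set of lattices of covolume $\sqrt d$ on which $A_0$ is integral. It is a finite union of $H$-orbits, and so carries a measure. For $L\in Y_d$, let $\mathcal N(L)$ be the number of self-adjoint operators $T$ of norm $O(X)$ with $TL\subseteq L$ whose characteristic polynomial is irreducible over $\Q$ and whose class under Lemma \ref{lem:param} is not scalar. Call $L$ {\bf deep} if it has a nonzero vector of Euclidean length less than $X^{-\vartheta}$.

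\begin{lemma}\label{lem:cusp}
Let $n\geq2$, and let $d\leq X^\eta$ be squarefree, with $d>1$ if $n=2$. Then $\int_{Y_d}\mathcal N\ll X^{n(n+1)/2+O(\eta)}$. The deep lattices contribute $\ll X^{n(n+1)/2-\vartheta+O(\eta)}$.
\end{lemma}

\begin{proof}
Let $Y_d(t)$ be the set of lattices whose successive minima lie in dyadic ranges about $t_1\leq\dots\leq t_n$, so that $\prod t_i\asymp\sqrt d$. We claim that
\begin{equation}\label{eq:cuspvol}
\vol Y_d(t)\ll\prod_{i<j}\frac{t_i}{t_j}\prod_{i\leq j}(1+t_it_j),\qquad\mathcal N(L)\ll\prod_{i\leq j}(1+Xt_it_j)\quad(L\in Y_d(t)).
\end{equation}
For the second bound, note that $T$ is determined by the integers $A_0(Tv_i,v_j)\ll Xt_it_j$, where $v_1,\dots,v_n$ is a reduced basis. For the first, consider the space $\mathrm{SL}_n(\R)\times_HY_d$ of pairs $(L,A)$, where $L$ has covolume $\sqrt d$ and $A\in\mathrm{SL}_n(\R)A_0$ is integral on $L$. Translating $Y_d(t)\times\{A_0\}$ by a fixed compact neighborhood of the identity gives a set of measure $\gg\vol Y_d(t)$. Now forget $A$, which preserves measure locally. The image consists of lattices with minima $\asymp t_i$, and so has measure $\ll\prod_{i<j}t_i/t_j$ by reduction theory. Since $A$ is bounded, each fiber has $\ll\prod_{i\leq j}(1+t_it_j)$ points. This proves the claim.

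If $n=2$, then $L$ is anisotropic, so $1\ll t_1\leq t_2\ll\sqrt d$ and the lemma follows. Let $n\geq3$, put $k=\lfloor n/2\rfloor$, and suppose that $T$ is counted by $\mathcal N(L)$. Identify $(L\otimes\Q,T)$ with $(V_\delta,\theta)$, and let $U_i$ be the span of $v_1,\dots,v_i$. If $t_it_j$ is sufficiently small then $U_i\perp U_j$, and if $Xt_it_j$ is sufficiently small then also $\theta U_i\perp U_j$. The form is nondegenerate and $\theta$ preserves no proper nonzero subspace, so
\[
1\ll t_it_{n+1-i}\ll d,\qquad Xt_it_{n-i}\gg1.
\]

To use the hypothesis on $\delta$, observe that if $0<\dim U=i<n$ and $\dim(U+\theta U)\leq i+1$, then $U=\langle v,\theta v,\dots,\theta^{i-1}v\rangle$ for some $v$. This follows by induction, applied to $U\cap\theta^{-1}U$. Suppose that $n$ is odd and $Xt_k^2$ is small. Then $U_k+\theta U_k\subseteq U_k^\perp$, and the observation applies to $U_k$. Suppose instead that $n$ is even and both $t_k$ and $Xt_{k-1}t_k$ are small. Then $U_{k-1}+\theta U_{k-1}\subseteq U_k^\perp=U_k$, and the observation applies to $U_{k-1}$. In both cases we obtain $\Tr(\delta v^2\theta^r/f'(\theta))=0$ for $0\leq r\leq n-2$. Then $\delta v^2\in\Q$, which is excluded. Hence $Xt_k^2\gg1$ if $n$ is odd. If $n$ is even we get $Xt_{k-1}t_k\gg1/d$, since $t_k\gg1$ implies $t_{k+1}\ll dt_k$.

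Write $t_i=X^{-u_i}$. The constraints leave $(\log X)^{O(1)}$ dyadic ranges. After moving $u$ by $O(\eta)$, they become
\[
u_{n+1-i}=-u_i,\qquad0\leq s_i:=u_i-u_{i+1}\leq1,\qquad
\begin{cases}2u_k\leq1&(n\text{ odd}),\\u_{k-1}+u_k\leq1&(n\text{ even}).\end{cases}
\]
Write $x^+=\max(x,0)$. By symmetry, $\sum_{i<j}(u_i-u_j)=\sum_{i,j}(u_i+u_j)^+$. The product of the bounds in \eqref{eq:cuspvol} is therefore $X^{n(n+1)/2+E+O(\eta)}$, where
\[
E=\sum_{i\leq k}\Big((2u_i-1)^+-\sum_{j>i}\min\big(1,(u_i+u_j)^+\big)\Big).
\]
For $i\leq a<k$, the terms $j=a+1$ and $j=n-a$ of the inner sum are each at least $s_a$. Together they give at least $2(u_i-u_k)\geq(2u_i-1)^+$, so every $i$ contributes at most $0$. For $i=1$ we gain more. If $n$ is odd, the unused term $j=k+1$ equals $\min(1,u_1)$. If $n$ is even, the term $j=k$ is at least $u_{k-1}+u_k=s_{k-1}+2u_k$, so the inner sum is at least $2u_1$. Thus $E\leq-\min(1,u_1)$, and both assertions follow.
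\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
We use Bhargava's averaging method in adelic form (compare \cite{Poonen}).

\emph{Lattices.} For $i\in I$, choose a $\theta$-stable lattice $\Lambda_i\subset V_{\delta_i}$ as follows. At $p\in\Sigma$ the class $\delta_i$ is trivial, and we take a unimodular copy of $\Z_p[\theta]$. At any other $p$ we take the unique fractional ideal for which $\delta_i\Lambda_{i,p}^2$ is integral and squarefree. By Lemma \ref{lem:local}, $\Lambda_i$ is integral of determinant $\pm c_i$. It is split over $\R$. There are $X^{O(\eta)}$ possible genera of such lattices, and for now we fix the genera and a lattice $\Lambda_i$ in each.

Let $G=\prod_{i\in I}\SO(\Lambda_i)$. Let $W$ be the affine space of tuples consisting of a self-adjoint operator $T_i$ on $\Lambda_i\otimes\Q$ for each $i\in I$ and a monic polynomial $f_i$ for each $i\notin I$. A point of $W$ determines $\ff$. If $\Delta(\ff)\ne0$ it also determines $\delta$, where we set $\delta_i=c_i$ for $i\notin I$. Let $\Omega_p\subset W(\Q_p)$ be defined by $T_i\Lambda_{i,p}\subseteq\Lambda_{i,p}$ and $f_i\in\Z_p[x]$, together with the following conditions:
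\begin{itemize}
\item if $p\mid q$ is a $\tau$-prime, then $\ff\equiv\ba\bmod p^2$ and $\delta$ satisfies the conditions of Lemma \ref{lem:local};
\item if $p\mid q$ is exceptional, then $\ff\equiv\ba\bmod p^2$ and each $T_i\bmod p$ has a cyclic vector;
\item if $p_0<p\leq z$ and $p\nmid q$, then $p\nmid\Delta(\ff)$.
\end{itemize}
These are congruence conditions modulo $p^2$. Indeed, $\delta(r_i)$ is the class of $f_i'(r_i)(v,v)$, where $v$ generates the $r_i$-eigenspace in $\Lambda_{i,p}$. This eigenspace is an orthogonal summand, determined modulo $p^2$ by $T_i\bmod p^2$, and $\ord_p(v,v)\leq1$.

At infinity, identify $\Lambda_i\otimes\R$ with $(\R^{n_i},A_0)$. Let $\Omega_\infty$ be a box in which the entries of the $T_i$ are $O(X)$ and the $f_i$ with $i\notin I$ obey the height condition. The Gram matrix of $1,\theta,\dots,\theta^{n-1}$ in $V_1$ is antitriangular, with ones on the antidiagonal. Hence, if $f$ has bounded coefficients, $(V_1,\theta)$ is isomorphic over $\R$ to $(A_0,T)$ with $T$ bounded. By scaling, we can choose $\Omega_\infty$ so that each of our real orbits has a point whose translates by a fixed compact neighborhood $U_\infty$ of the identity lie in $\Omega_\infty$.

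Put $\Omega=\prod_v\Omega_v$ and $U=U_\infty\times G(\widehat\Z)$. Distinct pairs $(\ff,\delta)$ give distinct $G(\Q)$-orbits, whose stabilizers have bounded order. On unfolding, we see that the number of pairs belonging to our genera is
\begin{equation}\label{eq:unfold}
\ll\frac1{\vol U}\int_{G(\Q)\backslash G(\A)}\#\{w\in W(\Q):h^{-1}w\in\Omega\}\,dh,
\end{equation}
where we count only those $w$ for which $f_i$ is irreducible and $\delta_i$ is not scalar for all $i\in I$.

\emph{The integral.} An adele $h$ determines lattices $L_i\in Y_{c_i}$, and the operators being counted preserve them. By Lemma \ref{lem:cusp}, the $h$ for which some $L_i$ is deep contribute $\ll X^{\nu-\vartheta+O(\eta)}$, even after summing over the genera. If $L_i$ is not deep and $v_1,v_2,\dots$ is a reduced basis, the operators $x\mapsto(x,v_a)v_b+(x,v_b)v_a$ preserve $L_i$, span the self-adjoint operators, and have norm $O(X^{1/2})$. So for all other $h$, Lemma \ref{lem:sieve} shows that the integrand is $\ll\vol\Omega$, where $W(\A)$ has its Tamagawa measure.

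Each $\SO(\Lambda_i)$ has Tamagawa number $2$ \cite{Weil}. When $n_i=2$ this group is an anisotropic torus, as $c_i>1$, and the product of local measures converges conditionally. The remaining $h$ therefore contribute $\ll\prod_v\vol\Omega_v/\vol U_v$ to \eqref{eq:unfold}.

\emph{The local factors.} Write $T=h\,\mathrm{diag}(\lambda)h^{-1}$ over $\overline\Q$. Then $dT$ and $dh\wedge df$ are both constant multiples of $\prod_{a<b}(\lambda_a-\lambda_b)\,dh\wedge d\lambda$. We may thus scale the invariant form $dh$ so that $dT=\pm dh\wedge df$, after which each local ratio depends only on local data. The ratio at infinity is $\ll X^\nu$. The ratio at $2$ is bounded, since there are finitely many unimodular $\Z_2$-lattices of each rank.

At an odd prime where no extra condition is imposed, the index $i\in I$ contributes $p^{\dim\SO(\Lambda_i)}/|\SO(\Lambda_i)(\F_p)|$. This is $1+O(p^{-2})$ if $n_i\geq3$, and $(1-\leg{c_i}p/p)^{-1}$ if $n_i=2$. Using the trivial bound for $z<p\leq X$ and \eqref{eq:onesided} for $p>X$, we find that the product of these factors is $\ll C^l$.

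At an exceptional $p\mid q$, the lattice $\Lambda_{i,p}$ is free over $\Z_p[T_i]$. The $\mathrm O(\Lambda_{i,p})$-orbits with given $f_i$ then inject into $\Z_p[T_i]^\times/2$, so the ratio is $\ll p^{-2(2g+1)}$.

At the remaining primes, $(f_i,\delta_i)$ determines the local lattice. It therefore occurs for just one isometry class of $\Lambda_{i,p}$, where it gives a single $\mathrm O(\Lambda_{i,p})$-orbit, with stabilizer $\mu_2(K_{i,p})$. Summed over isometry classes, the ratio is thus at most the integral, over the permitted $\ff$, of
\begin{equation}\label{eq:mass}
\sum_\delta\prod_{i\in I}\frac2{|\mu_2(K_{i,p})|}.
\end{equation}
Here $\delta$ runs over the local classes that satisfy Lemma \ref{lem:local} and have $\Nm\delta_i=c_i$ for $i\in I$ and $\delta_i=c_i$ for $i\notin I$.

There are $|\mu_2(K_{i,p})|$ classes with even valuations in $K_{i,p}^\times/2$. The norm maps them onto $\Z_p^\times/2$ as soon as $K_{i,p}$ has an unramified factor. An index $i\in I$ not involved in \eqref{eq:glue} therefore contributes $1$ to \eqref{eq:mass}, unless $K_{i,p}$ is a ramified quadratic field, when it contributes $1+\leg{c_i}p$. An index $i\in I$ involved in \eqref{eq:glue} contributes $1/2$ for each of the two values of $\delta(r_i)$ with the same valuation as $c_i$, and \eqref{eq:glue} matches these with the two values of $\delta(r_j)$. So \eqref{eq:mass} equals $1$ at a good prime and $\mu_p$ at a $\tau$-prime. A genus is determined by its localizations, and the proposition follows on summing over genera.
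\end{proof}

\section{The average size of the Selmer group}

Summing $\M_\sigma(\dd)$ over the data produces partial Euler products for $L(1,\chi)$. The following lemma, proved in the usual way for moments of such values, shows that they are harmless. Put $P(c)=\sum_{p_0<p\leq z}\leg cp/p$.

\begin{lemma}\label{lem:L}
Let $h\geq0$ be multiplicative, supported on squarefree integers, and bounded on primes. For fixed $b>0$, uniformly in $z$ and $Y\geq2$, we have
\[
\sum_{Y/2<c\leq Y}h(c)e^{bP(c)}\ll\frac Y{\log Y}\exp\Big(\sum_{p\leq Y}\frac{h(p)}p\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:onesided}, we may omit from $P(c)$ the primes above $Y^{1/4}$, and we may assume that $Y$ is large. Let $y=(\log Y)^B$, with $B$ a large constant. By periodicity, the part of $P(c)$ with $y<p\leq Y^{1/4}$ has mean square $\ll1/y$ over $c\leq Y$. It therefore exceeds $1$ for only $O(Y/y)$ integers $c$. By Cauchy--Schwarz these contribute $\ll Yy^{-1/2}(\log Y)^{O(1)}$, which is acceptable. The primes between $\frac1{10}\log Y$ and $y$ contribute $O(1)$ to $P(c)$.

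Let $Q\leq Y^{1/5}$ be the product of the remaining primes, and write $c=c'c''$ with $c'\mid Q$ and $(c'',Q)=1$. By Shiu's theorem \cite{Shiu}, the sum of $h(c'')$ over $c''\leq Y/c'$ in a reduced class modulo $Q$ is
\[
\ll\frac{Y}{c'\varphi(Q)\log Y}\exp\Big(\sum_{p\leq Y,\ p\nmid Q}\frac{h(p)}p\Big).
\]
The mean of $\exp(b\sum_{p\mid Q}\leg{c'c''}p/p)$ over these classes is at most $\prod_p\cosh(b/p)\ll1$. Summing over $c'$ finishes the proof.
\end{proof}

Given a shape $\sigma$, set $\lambda_{ii}=\rho_{ii}=1$. For $i\neq j$ set $\rho_{ij}=1/2$, and set $\lambda_{ij}=1$ if $i,j\notin I$ and $c_i=c_j$, and $\lambda_{ij}=1/2$ otherwise. For fixed positive weights $y=(y_\tau)$, define
\[
\beta(\sigma,y)=\sum_{\tau\in\mathcal T}(y_\tau\lambda_\tau-1)+\sum_{\tau\in\Gamma}y_\tau\rho_\tau.
\]
Put $y(\ff)=\prod_\tau y_\tau^{\omega_\tau(\ff)}$, and let $y(\dd)$ be the same product restricted to the primes dividing $q$.

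\begin{proposition}\label{prop:sum}
For every fixed $C$ and $y$, we have
\begin{equation}\label{eq:sum}
\sum_\dd C^{|\dd|}y(\dd)\M_\sigma(\dd)\ll X^\nu(\log X)^{\beta(\sigma,y)}.
\end{equation}
Consequently, the average of $y(\ff)N_\sigma(\ff)$ over $\E(X)$ is $\ll(\log X)^{\beta(\sigma,y)}$.
\end{proposition}

\begin{proof}
The second statement follows from the first and Proposition \ref{prop:count}, since $y(\ff)\leq C^{|\dd|}y(\dd)$ and there are $X^{O(\eta)}$ data.

Fix $l$, and let $B$ be a large constant. Since $q>X^{\eta/2}$ unless $l=1$, we have $1\ll_Be^{-B2^{l-1}}q^{B/\log z}$. Insert this factor. For fixed $(e_\tau)$, extend the sum to all $\ba$ and all squarefree multiples $q$ of $\prod e_\tau$ composed of primes in $(p_0,z^2]$. The sum then factors over primes, and we evaluate it using \eqref{eq:dens}.

A prime $p\mid e_\tau$ contributes $h_\tau(p)/p$, where
\[
h_\tau(p)=y_\tau\rho_\tau p^{B/\log z}(1+O(p^{-1/2})).
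\]
This is clear from the definition of $\mu_p$, except when $\tau$ joins two linear factors. In that case there is a third factor of $F$, and varying its constant term shows that \eqref{eq:glue} holds for a proportion $1/2+O(1/p)$ of the classes $\ba$.

For a $\tau$-prime not dividing $e_\tau$, the number $\mu_p$ is either $\lambda_\tau$ or $\lambda_\tau(1+\leg cp)$, where $c>1$ is a product of some of the $e_{\tau'}$ with $\tau'\in\Gamma$. Which case occurs, and which product, depends only on $\sigma$ and $\tau$. The primes in $(z,z^2]$, the exceptional classes, and the factors $p^{B/\log z}$ change the Euler product by $O_B(1)$. Restoring the Euler factors at primes dividing the $e_\tau$ only changes the error term in $h_\tau(p)$. So the contribution of $l$ to \eqref{eq:sum} is
\[
\ll_BX^\nu C^{2^l}e^{-B2^{l-1}}(\log z)^{\sum_\tau(y_\tau\lambda_\tau-1)}\sum_{(e_\tau)}\prod_{\tau\in\Gamma}\frac{h_\tau(e_\tau)}{e_\tau}\prod_ce^{b_cP(c)}.
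\]
Here $h_\tau$ is multiplicative and supported on squarefree $z^2$-smooth integers, $\prod e_\tau\leq X$, and the last product has boundedly many factors, with constants $b_c>0$.

If the last product is nonempty, it is at most $\sum_ce^{bP(c)}$, where $b=\sum b_c$. In each term, merge the variables dividing $c$ into one and apply Lemma \ref{lem:L} dyadically. If $\kappa>0$ is the sum of $y_\tau\rho_\tau$ over these variables, they contribute
\[
\ll_B\sum_{1\leq k\ll\log X}k^{-1}\min(k,\log z)^\kappa\ll l(\log z)^\kappa.
\]
Each other variable contributes $\ll_B(\log z)^{y_\tau\rho_\tau}$. As $\log z=2^{-l}\eta\log X$, the contribution of $l$ is $\ll_BX^\nu(\log X)^{\beta(\sigma,y)}C^{2^l}e^{-B2^{l-1}}$, with a new constant $C$ independent of $B$. For large $B$, the sum over $l$ converges.
\end{proof}

\begin{lemma}\label{lem:graph}
We have $\beta(\sigma,1)\leq0$ unless $m\in\{2,3\}$ and $\Gamma$ consists of $m-1$ loops. In that case $\beta(\sigma,1)=1/2$.
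\end{lemma}

\begin{proof}
Suppose that $\Gamma$ has $a$ loops, and $b$ isolated edges joining two linear factors. These contribute $1$ and $1/2$ each, respectively, and no other $\tau$ contributes a positive amount. They involve $s=a+2b$ vertices. The corresponding factors have even total degree, so $m\geq s+1$. There are $s(2m-s-1)/2$ pairs $i<j$ meeting these vertices, and all but $b$ of them contribute $-1/2$. Hence
\[
\beta(\sigma,1)\leq a+b-\frac{s(2m-s-1)}4=\frac{s(s+5-2m)}4-b.
\]
The right side is positive only if $b=0$ and $(s,m)$ is $(1,2)$ or $(2,3)$. In these cases equality holds and the value is $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
Loops occur only at quadratic factors, so the upper bounds for the average of $|\Sel_2|$, and indeed of $|S(\ff)|$, follow from \eqref{eq:shapes}, Proposition \ref{prop:sum}, and Lemma \ref{lem:graph}.

For the lower bound in the two special types, write $2^{t(\ff)}=y(\ff)$, so that $\sum_\tau(y_\tau-1)=1/2$. Take $z=X^\eta$. Consider the $\ff$ for which the primes in $(p_0,z]$ dividing $\Delta$ are not exceptional and have product $q\leq z$. For these, $\Delta$ has $O(1)$ other prime factors. By Corollary \ref{cor:lower} and Lemma \ref{lem:sieve}, the average of $|\Sel_2|$ is
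\[
\gg(\log z)^{-|\mathcal T|}\sum_{q\leq z}\prod_{p\mid q}\frac{\sum_\tau y_\tau+O(p^{-1/2})}p\gg(\log X)^{1/2},
\]
where $q$ runs over squarefree integers with no prime factor up to $p_0$. The tuples excluded from $\E(X)$ are negligible here, as the weights are $X^{o(1)}$.

Finally, take the type $(2,2,2g-3)$ and a shape $\sigma$ with $\Gamma=\{11,22\}$. Apply Proposition \ref{prop:sum} to $\sigma$ with $y(\ff)=2^{-t(\ff)/2}$, and to the shape of the identity element with $y(\ff)=2^{t(\ff)/2}$. Both exponents equal $2(\sqrt2-1)+3(1/\sqrt2-1)$, which is negative. Thus $2^{-t/2}N_\sigma$ and $2^{t/2}$ have bounded averages, and by Cauchy--Schwarz so does $N_\sigma^{1/2}$. The last assertion now follows from \eqref{eq:shapes}.
\end{proof}

\section{A second descent}

From now on the type is $(2,n)$, with $n=2g-1\geq3$. Write $K=K_1=\Q(\theta)$, $D=\Delta_{11}$, and $\alpha=f_2(\theta)$, so that $R:=\Delta_{12}=\Nm_{K/\Q}\alpha$.

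We have $J[2]=M_1\oplus M_2$, where $M_1$ is spanned by the points $(r,0)-\infty$ with $f_1(r)=0$ and $M_2=M_1^\perp$. The sum $P_0$ of these two points is the rational point of order two. Let $\phi\colon J\to J'=J/\langle P_0\rangle$ be the quotient map, and define $\psi\colon J'\to J$ by $\psi\phi=2$.

The module $M=J'[2]/\phi(M_2)$ is an extension of $\langle P_0\rangle$ by $J[2]/P_0^\perp$. Its class is obtained by pairing the Kummer class of $P_0$ with $P_0$, and so equals $\Nm_{K_2/\Q}(f_1)=R$. Hence $M$ is the Weil restriction of $\mu_2$ from the algebra $\Q[\sqrt R]$. We fix such an isomorphism for the universal family over $\Z[\text{coefficients}][1/2\Delta]$. The Kummer map then gives homomorphisms
\[
\partial\colon J'(k)\to k[\sqrt R]^\times/2,\qquad k=\Q\text{ or }\Q_v.
\]
The composite $\Nm\partial$ is the usual injection $J'(k)/\phi J(k)\to k^\times/2$. If $\Nm\partial(P)=c$, then $\psi(P)$ has Kummer class $(c,1)$.

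If $p$ is a $11$-prime, then $R$ is a nonzero square modulo $p$. Thus $\Q_p[\sqrt R]=\Q_p\times\Q_p$, and we label the factors by the square roots of $R\bmod p$.

\begin{lemma}\label{lem:local2}
Let $P\in J'(\Q_p)$.
\begin{enumerate}
\item If $p$ is good or a $22$-prime, then all valuations of $\partial(P)$ are even.
\item If $p$ is a $11$-prime, then $\partial(P)$ is determined by $\Nm\partial(P)$ and $\ff\bmod p^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k=\Q_p^{\rm nr}$. The proof of Lemma \ref{lem:local}(1) applies over unramified extensions, and shows that $J(k)=2J(k)$. Hence $P$ lies in $\phi J(k)+(\ker\psi)(k)$. Now $\ker\psi=\phi(M_1)\oplus\phi(M_2)$ and $M_1$ is unramified, so $(\ker\psi)(k)\subseteq\phi J(k)$. Thus $P\in\phi J(k)\subseteq2J'(k)$.

(2) If $\Nm\partial(P)=1$, then $P=\phi(Q)$, and $\partial(P)$ is the scalar $\Nm\delta_1$, where $\delta$ is the Kummer class of $Q$. This is a square, because $\delta_1$ has even valuation in a ramified quadratic field. So for fixed $\ff$, the norm is injective on the image of $\partial$.

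To vary $\ff$, let $\OO$ be the completed local ring of $\Z[\text{coefficients}]$ at the point $\ff\bmod p$. It is regular, and $D$ is a prime element. Hence $H^1(\OO[1/D],\mu_2)=\langle u,D\rangle$, where $u$ is a quadratic nonresidue. For any section of $J'$ over $\OO[1/D]$, the class $\partial$ lies in $\langle u,D\rangle^2$, so its specializations at $11$-primes depend only on $\ff\bmod p^2$. It remains to find sections for which $\Nm\partial$ equals $D$ and $u$.

For the first, take $\phi((\theta,0)-\infty)$. For the second, let $\mathcal J$ be the relative $\mathrm{Pic}^0$ of the nodal curve over $\OO$. The divisor $f_1=y=0$ is locally cut out by $y$, so $P_0\in\mathcal J(\OO)$. By Lang's theorem there is a point $\bar Q$ of the special fiber with $\mathrm{Frob}(\bar Q)=\bar Q+P_0$. Lift $2\bar Q$ to $Q_2\in\mathcal J(\OO)$. Multiplication by $2$ is \'etale, so over the unramified quadratic extension of $\OO$ there is a unique lift $Q$ of $\bar Q$ with $2Q=Q_2$. Its conjugate is $Q+P_0$, and $\phi(Q)$ is the required section.
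\end{proof}

\begin{proposition}\label{prop:second}
For every fixed $C$, the average of $C^{|\Sigma(\ff)|}\,|J'(\Q)/\phi J(\Q)|$ over $\E(X)$ is bounded.
\end{proposition}

\begin{proof}
After enlarging $C$, it suffices to count the classes $c=\Nm\partial(P)$ for which $\partial(P)$ is trivial at all places of $\Sigma$. By Lemma \ref{lem:local}, such a $c$ is a product of $11$-primes dividing $q$, and it is a square at all places of $\Sigma$ and at all $12$-primes. We may ignore the two classes $c=1$ and $c=D$. Indeed, the average of $C^{|\Sigma|}$ is bounded, by Proposition \ref{prop:count} and \eqref{eq:sum} for the shape of the identity.

Each $\ff$ contributes $X^{o(1)}$. So we may also assume that $|D|\geq X^{7/4}$ and that $\ell=[\OO_K:\Z[\theta]]$ is at most $X^\eta$, since these conditions fail for a proportion $O(X^{-\eta})$ of the $f_1$.

Attach to $(\ff,c)$ a datum $\dd$ of shape $\sigma_0=(\emptyset,\{11\})$, with $e_{11}=c$. Let $\mathcal P$ be the set of $11$-primes dividing $q$. Take the weights $y_{11}=1/2$, $y_{12}=2$, and $y_{22}=1$. We will show that the number of $\ff$ with datum $\dd$ is
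\begin{equation}\label{eq:goal}
\ll C^{|\dd|}y(\dd)\M_{\sigma_0}(\dd).
\end{equation}
Since $\beta(\sigma_0,y)=0$, the proposition will then follow from \eqref{eq:sum}.

Write $f_2=hf_1+\rho$ with $\deg\rho\leq1$, and fix a pair $(f_1,h)$ that occurs. Then $\ff$ is determined by $\alpha=\rho(\theta)\in\Z[\theta]$, whose conjugates are $O(X^n)$. Put $E=\Q(\sqrt c)$ and $L=K(\sqrt c)$. The quadratic extension $L/K$ is everywhere unramified. It splits above $\Sigma$ and above the $12$-primes, and $\alpha$ is a unit at all other primes. By Hasse's norm theorem, $\alpha=\Nm_{L/K}\gamma$ for some $\gamma\in L$. A bar will denote conjugation in $L/K$ and in $E/\Q$, and $\TT$ will be the norm one torus of $L/K$.

\emph{A reciprocity condition.} Give $E$ the form $\Tr(x\bar y)$. The operator $x\mapsto\Nm_{L/E}(\gamma)\bar x$ is self-adjoint and has characteristic polynomial $x^2-R$. By Lemma \ref{lem:param} it defines a class $b(\gamma)\in\Q[\sqrt R]^\times/2$ of norm $c$. The same definition applies over $\Q_v$. Conjugating the operator by multiplication by $\Nm_{L/E}\xi$ shows that
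\[
b(\gamma\xi/\bar\xi)=\Nm_{L/\Q}(\xi)\,b(\gamma).
\]
If $c$ is a square in $\Q_v$, we may write $\gamma=(\gamma',\gamma'')\in K_v\times K_v$. Taking an isotropic vector as generator then gives $b(\gamma)=\Nm_{K/\Q}\gamma'=\Nm_{K/\Q}\gamma''$ in $\Q_v[\sqrt R]^\times/2$.

Let $\Omega_\infty\subset L\otimes\R$ be a box about the origin whose sides are a large constant times $X^{n/2}$. Let $\Omega_p$ be the set of $\gamma\in\OO_{L,p}$ with $\Nm_{L/K}\gamma\in\Z_p[\theta]$ for which the resulting $\ff$ satisfies $\ff\equiv\ba\bmod p^2$ if $p\mid q$, and $p\nmid\Delta$ if $p_0<p\leq z$ and $p\nmid q$. If $p\mid\ell$, or if $p\mid q$ is exceptional, then $p\in\Sigma$, and we require in addition that $\gamma'$ or $\gamma''$ be a unit.

For $p\in\mathcal P$, Lemma \ref{lem:local2} shows that the localization $\partial_p$ of $\partial(P)$ is determined by $\dd$. For $\gamma_p\in\Omega_p$, the classes $b(\gamma_p)$ and $\partial_p$ have the same norm. Hence $b(\gamma_p)=a_p(\gamma_p)\partial_p$ for a unique $a_p(\gamma_p)\in\Q_p^\times/2$. This depends only on $\gamma_p\bmod p^2$, by the eigenvector argument in the proof of Proposition \ref{prop:count}.

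For $r\in\mathcal P$, let $r^*=\pm r\equiv1\pmod4$. For $\gamma\in\Omega=\prod_v\Omega_v$ and $w=\xi/\bar\xi\in\TT(\A_K)$, define products of Hilbert symbols
\[
\varepsilon_r(\gamma)=\prod_{p\in\mathcal P}(a_p(\gamma_p),r^*)_p,\qquad\chi_r(w)=\prod_v(\Nm_{L/\Q}\xi_v,r^*)_v.
\]
Each $\chi_r$ is a character of $\TT(K)\backslash\TT(\A_K)=\A_L^\times/L^\times\A_K^\times$. We claim that for each of our $\alpha=\Nm_{L/K}\gamma$ there is a $w$ with
\begin{equation}\label{eq:recip}
w\gamma\in\Omega\qquad\text{and}\qquad\varepsilon_r(w\gamma)=\chi_r(w)\quad\text{for all }r\in\mathcal P.
\end{equation}

To see this, write $b(\gamma)=a\,\partial(P)$ with $a\in\Q^\times$. For an idele $\xi$, put $A_v=a\Nm_{L/\Q}\xi_v$, so that $b(w_v\gamma)=A_v\partial(P)$ locally. We choose $\xi_v$ place by place, using Hilbert's Theorem 90.
\begin{itemize}
\item For $v\in\Sigma$, arrange that $w_v\gamma=(1,\alpha)$, or $(X^{n/2},X^{-n/2}\alpha)$ if $v=\infty$. Both $b(w_v\gamma)$ and $\partial(P)$ are trivial, so $A_v$ is $1$ or $R$ modulo squares. Exchanging the two coordinates multiplies $A_v$ by $R$, so we can make $A_v$ a square.
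\item At a $12$-prime dividing $q$, the same exchange lets us make the valuation of $A_v$ even.
\item At all other primes, arrange that $w_v\gamma$ is a unit. If $v\notin\mathcal P$, the operator defining $b(w_v\gamma)$ preserves the unimodular lattice $\OO_{E,v}$, so $b(w_v\gamma)$ has even valuations. By Lemma \ref{lem:local2}(1), so does $A_v$.
\end{itemize}
Now $(A_v,r^*)_v=1$ for $v\notin\mathcal P$, while $A_p=a_p(w_p\gamma)$ for $p\in\mathcal P$. Hilbert reciprocity for $(a,r^*)$ gives \eqref{eq:recip}.

Let $U$ be the product of a fixed small neighborhood of the identity at infinity and the maximal compact subgroups of $\TT$ at the finite places. Then \eqref{eq:recip} holds throughout $wU$. Indeed, as $L/K$ is unramified, an element of $U_p$ is $\xi/\bar\xi$ with $\xi$ a unit. It changes both sides equally if $p\in\mathcal P$, and changes neither side otherwise. The number of $\alpha$ is therefore at most
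\begin{equation}\label{eq:torus}
\frac1{\vol U}\int_{\TT(K)\backslash\TT(\A_K)}\#\{\gamma\in L^\times:\text{\eqref{eq:recip} holds}\}\,dw.
\end{equation}

\emph{The count.} For fixed $w$, the vectors $w_\infty\gamma$ with $w\gamma$ integral form a lattice in $L\otimes\R\cong\R^4$, of covolume $\asymp|\mathrm{disc}\,K|\ll X^2$. Its nonzero vectors have norm at least $1$ in absolute value, so its successive minima satisfy $1\ll t_1\leq\dots\leq t_4$. It is stable under $\sqrt c$, which preserves no three-dimensional rational subspace, so $t_4\ll\sqrt c\,t_3$. Hence $t_4\ll c^{1/4}X$. Since $n\geq3$, the box $\Omega_\infty$ is large enough for Lemma \ref{lem:sieve}, which we apply with modulus $q^2\ell$. The density hypothesis holds because $\Delta_{12}\Delta_{22}$ is a nonzero polynomial in $\rho$ modulo every $p>p_0$. The integrand in \eqref{eq:torus} is thus
\[
\ll\vol\{\gamma\in\Omega:\varepsilon_r(\gamma)=\chi_r(w)\text{ for all }r\in\mathcal P\}.
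\]

A nonempty product of the $\chi_r$ is trivial only if the corresponding quadratic field lies in $L$. So the image of $(\chi_r)_r$ has index at most $4$ in $\{\pm1\}^{\mathcal P}$. As $\TT$ has Tamagawa number $2$, we conclude that \eqref{eq:torus} is $\ll2^{-|\mathcal P|}\vol\Omega/\vol U$.

We compute this ratio using $d\gamma=dw\,d\alpha$. Giving each $\OO_{K,p}$ volume one introduces a factor $|\mathrm{disc}\,K|^{-1/2}$, and the place at infinity contributes $\ll X^{2n}$. At a prime $p\mid q\ell$, the permitted $\alpha$ have volume $|\ell q^4|_p$. Above each such $\alpha$ there is one $U_p$-orbit if $p$ is a $11$- or $22$-prime, and there are at most two otherwise. A prime $p\nmid q$ in $(p_0,z]$ contributes the proportion $\pi_p(f_1,h)$ of $\rho\bmod p$ with $p\nmid\Delta$. Every other prime contributes its Euler factor in $L(1,\chi_{L/K})=L(1,\chi_c)L(1,\chi_{cD})$, and the product of these is $\ll C^l$ by \eqref{eq:onesided}. Since $|D|=\ell^2|\mathrm{disc}\,K|$, the number of $\alpha$ is
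\[
\ll C^{|\dd|}y(\dd)\frac{X^{2n}}{|D|^{1/2}q^4}\prod_{p_0<p\leq z,\ p\nmid q}\pi_p(f_1,h).
\]

It remains to sum over $(f_1,h)$. These pairs lie in a fixed class modulo $q^2$, in an $n$-dimensional box of volume $\ll X^{\nu-2n+1}$. Divide the box into cubes of side $X^{1/2}$. On a cube meeting $|D|\geq X^{7/4}$, the value of $|D|$ is constant up to a bounded factor, and we apply Lemma \ref{lem:sieve} to the functions $\pi_p(f_1,h)$, whose means are $\pi_p$. The mean of $|D|^{-1/2}$ over the box is $O(1/X)$, and \eqref{eq:goal} follows.
\end{proof}

\section{The distribution of the rank and the Tate--Shafarevich group}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
For all types other than $(2,2g-1)$, this follows from Theorem \ref{thm:selmer}. For that type, let $W$ be the intersection of $S^\flat(\ff)$ with the Kummer image of $J(\Q)$, so that $2^{\rank J(\Q)}\leq C_0^{|\Sigma|}|W|$.

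If some element of $W$ has nonscalar first component, then at least half do. In that case $C_0^{|\Sigma|}|W|\leq2\sum N_\sigma(\ff)$, summed over the shapes with $1\in I$. This sum has bounded average, by Proposition \ref{prop:sum} and Lemma \ref{lem:graph}.

Otherwise, the second component of each element of $W$ has square norm and even valuations. It therefore lies in the group $S(f_2)$ attached to $f_2$ alone, that is, to the type $(2g-1)$. An element of the kernel of $W\to S(f_2)$ has the form $(c,1)$. It comes from $H^1(\Q,\langle P_0\rangle)$, and so from a point of $\psi J'(\Q)$. Hence
\[
2^{\rank J(\Q)}\leq|S(f_2)|\cdot C_0^{|\Sigma|}\,|J'(\Q)/\phi J(\Q)|.
\]
The first factor has bounded average by the proof of Theorem \ref{thm:selmer}, and the second by Proposition \ref{prop:second}. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sha}]
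The shapes with $\beta(\sigma,1)>0$ have $\Gamma=\{11\}$. For these, the weights $y(\ff)=2^{-t(\ff)}$ give $\beta(\sigma,y)=0$. By \eqref{eq:shapes} and Proposition \ref{prop:sum}, we therefore have
\[
|\Sel_2(J_\ff)|\leq Z(\ff)\,2^{\max(t(\ff),0)},
\]
where $Z$ has bounded average. By \eqref{eq:dens}, the average of $\omega_{\rm exc}$ is bounded, since $\Delta$ has $O(1)$ prime factors above $X^{1/2}$. Together with Corollary \ref{cor:lower}, this shows that $|\dim\Sel_2(J_\ff)-\max(t(\ff),0)|$ has bounded average. Since
\[
\dim\Sha(J_\ff)[2]=\dim\Sel_2(J_\ff)-\rank J_\ff(\Q)-1,
\]
Theorem \ref{thm:rank} gives the same conclusion for $\dim\Sha(J_\ff)[2]$.

It remains to show that $t(\ff)/\sqrt{2\log\log X}$ tends to a standard normal variable. As in \cite{KLO}, we use the method of moments. Let $Y=X^{(\log\log X)^{-1/4}}$. The primes above $Y$ contribute $O((\log\log X)^{1/4})$ to $t(\ff)$. The contribution of a prime $p_0<p\leq Y$ depends only on $\ff\bmod p^2$. It equals each of $1$ and $-1$ with density $1/p+O(p^{-3/2})$, and is otherwise $0$. The set $\E(X)$ is equidistributed, with a power saving, to all moduli $X^{o(1)}$. Each fixed moment of the truncated sum therefore agrees, up to $o(1)$, with that of a sum of independent variables with these laws. That sum has bounded terms, mean $O(1)$, and variance $(2+o(1))\log\log X$. Its normalized moments tend to those of the normal distribution, and the theorem follows.
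\end{proof}

\end{document}
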